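\documentclass{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{xcolor}
\usepackage{mdframed}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\newcommand{\Oish}{\widetilde{O}}
\newcommand{\Ostar}{O^{*}}
\newcommand{\dist}{\texttt{dist}}
\newcommand{\val}{\texttt{val}}
\newcommand{\load}{\texttt{load}}
\newcommand{\opt}{\texttt{opt}}

\title{Breaking the $\sqrt{n}$ Barrier for Approximating Directed Spanners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the sparsest $k$-spanner of an $n$-node unweighted directed graph can be approximated within a factor of $n^{1/2-1/160}\cdot(k\log n)^{O(1)}$ in randomized polynomial time.
For $5\le k\le n^{o(1)}$, this improves on the ratio $\Oish(n^{1/2})$ of Berman, Bhattacharyya, Makarychev, Raskhodnikova, and Yaroslavtsev (ICALP '11).
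Our proof shares its focus on pairs of nodes with the triangle analysis that Bodwin and Samborska developed for the directed flow-cut gap.

By a separate short argument, we also obtain an $\Oish(n^{1/2})$-approximation for unweighted Directed Steiner Forest, improving the ratio $O(n^{4/7+\varepsilon})$ of Abboud and Bodwin.
\end{abstract}

\section{Introduction}

We study approximation algorithms for \emph{spanners} \cite{PS89}.
A $k$-spanner of an unweighted directed graph $G=(V,E)$ is an edge set $H\subseteq E$ with $\dist_H(s,t)\le k\cdot\dist_G(s,t)$ for all nodes $s,t$.
Equivalently, $\dist_H(s,t)\le k$ for every edge $(s,t)\in E$.
Undirected graphs always have sparse spanners when $k$ is large, but directed graphs do not: a complete bipartite graph oriented from left to right has no spanner other than itself.
One therefore asks for a spanner that is nearly as sparse as the input allows.
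This is the \emph{Directed $k$-Spanner} problem.

Table \ref{tbl:prior} lists the known approximation ratios.
A sequence of improvements led to the ratio $\Oish(n^{1/2})$ of Berman et al.\ \cite{BBMRY13} in 2011.
The same paper gave $\Oish(n^{1/3})$ for $k=3$, and Dinitz and Zhang \cite{DZ16} extended that bound to $k=4$.
To our knowledge, the exponent $1/2$ has not been lowered for any constant $k\ge5$.
The known lower bounds do not explain this barrier.
For constant $k\ge 3$ the problem is quasi-NP-hard to approximate within $2^{\log^{1-\varepsilon}n}$ \cite{EP07}, and its flow LP has integrality gap $\Omega(n^{1/3-\varepsilon})$ \cite{DK11}.

\begin{table}[h]
\centering
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{ccc}
\textbf{Ratio} & \textbf{Notes} & \textbf{Citations}\\
\hline
$\Oish(n^{2/3})$ & $k=3$ only & \cite{EP05}\\
$\Oish(n^{1/3})$ & $k\in\{3,4\}$ only & \cite{BBMRY13,DZ16}\\
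\hline\hline
$\Oish(n^{1-1/k})$ & & \cite{BGJRW12}\\
$\Oish(n^{2/3})$ & allows edge lengths & \cite{DK11}\\
$\Oish(n^{1/2})$ & allows edge lengths & \cite{BBMRY13}\\
$n^{79/160+o(1)}$ & $k\le n^{o(1)}$ & \textbf{this paper}
\end{tabular}
\caption{\label{tbl:prior} Approximation ratios for Directed $k$-Spanner on $n$-node graphs.}
\end{table}

We lower the exponent by a constant that does not depend on $k$.
Throughout, $\Ostar(\cdot)$ hides a fixed polynomial in $k$ and $\log n$.

\begin{mdframed}[backgroundcolor=green!10]
\begin{theorem}[Main Result]\label{thm:main}
Directed $k$-Spanner on $n$-node unweighted graphs has a randomized polynomial-time algorithm with expected approximation ratio $\Ostar(n^{79/160})$.
\end{theorem}
\end{mdframed}

The running time is polynomial even when $k$ is part of the input.
We have not optimized the exponent.
For graphs with arbitrary edge lengths, or when $k$ exceeds a small power of $n$, we do not improve on \cite{BBMRY13}.

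\subsection{General Demand Pairs}

Our proof handles any set $P\subseteq V\times V$ of \emph{demand pairs} at distance at most $k$.
An edge set $H$ \emph{settles} $(s,t)$ if $\dist_H(s,t)\le k$.
Let $\opt$ be the minimum size of an edge set that settles all of $P$.

\begin{mdframed}[backgroundcolor=green!10]
\begin{theorem}\label{thm:pairs}
In randomized polynomial time, one can find an edge set that settles all of $P$ and has expected size $\Ostar(n^{79/160})\cdot(n+\opt)$.
\end{theorem}
\end{mdframed}

Theorem \ref{thm:main} is the case $P=E$, since $\opt\ge n/2$ once isolated nodes are removed.

\subsection{Relationship to Nearby Problems}

\paragraph{The Directed Flow-Cut Gap.}
Directed multicut also has a natural $O(n^{1/2})$ bound, due to Gupta \cite{Gupta03}.
Bodwin and Samborska \cite{BS26} recently reached $n^{1/3+o(1)}$ by studying connectivity among triples of nodes.
They show that paths which run into a common base path force some \emph{pair} of nodes to lie between many demand pairs, and they measure this with a value function.
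We use none of their lemmas directly, but our algorithm also looks for such pairs.
A pair of high value is a good pair to separate in their setting, and a good pair to connect in ours.

\paragraph{Transitive-Closure Spanners.}
A $k$-TC-spanner of $G$ is a $k$-spanner of its transitive closure \cite{BGJRW12}.
Theorem \ref{thm:main} applies directly.

\begin{mdframed}[backgroundcolor=green!10]
\begin{corollary}
The sparsest $k$-TC-spanner can be approximated within $\Ostar(n^{79/160})$ in randomized polynomial time.
\end{corollary}
\end{mdframed}

\paragraph{Steiner Forests and Distance Preservers.}
In \emph{unweighted Directed Steiner Forest}, we seek the fewest edges that connect every demand pair by a path of any length.
In \emph{Pairwise Distance Preserver}, that path must be a shortest path.
The optimum can be much smaller than $n$ in these problems, and the known ratios have stayed above $n^{1/2}$.
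Chlamt\'a\v{c}, Dinitz, Kortsarz, and Laekhanukit \cite{CDKL20} obtained $O(n^{3/5+\varepsilon})$ for both in unweighted graphs.
Abboud and Bodwin \cite{AB24} improved the Steiner forest ratio to $O(n^{4/7+\varepsilon})$.

\begin{mdframed}[backgroundcolor=green!10]
\begin{theorem}\label{thm:dsf}
Unweighted Directed Steiner Forest and directed Pairwise Distance Preserver have randomized polynomial-time $\Oish(n^{1/2})$-approximations.
The latter may have arbitrary positive edge lengths, with the objective still counting edges.
\end{theorem}
\end{mdframed}

\subsection{Organization}

Section \ref{sec:setup} reduces Theorem \ref{thm:pairs} to a lemma about a single phase of the algorithm, and Section \ref{sec:intuition} explains the ideas behind that lemma.
The proof then proceeds from the top down: each lemma in a gray box is used first and proved later.
Section \ref{sec:dsf} proves Theorem \ref{thm:dsf} and can be read independently.

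\section{Proof of Main Results}

\subsection{Setup, Notation, and the Main Lemma}\label{sec:setup}

We may assume that $k\le n$ and that $n$ is sufficiently large.
Add a loop at every node of $G$; loops are discarded from the final output.
Let $H^*$ be an optimal solution together with all loops, and let $m:=|H^*|=n+\opt$.
We may assume that $m$ is known, by trying every value and keeping the smallest output.

For each demand pair $j=(s_j,t_j)$, fix a walk
$$s_j=p^j_0,\ p^j_1,\ \dots,\ p^j_k=t_j$$
with exactly $k$ edges in $H^*$.
We call it the \emph{true walk} of $j$.
True walks appear only in the analysis.

\paragraph{Parameters.}
Set
$$\alpha:=\left\lceil n^{79/160}\right\rceil,\qquad K:=\left\lceil\frac{n^2}{\alpha^2m}\right\rceil,\qquad\beta:=\alpha K.$$
Our budget is $\Ostar(\alpha m)$ edges.
If $m\ge n^2/\alpha$ we can return all of $G$, so assume otherwise.
Then
\begin{equation}\label{eq:params}
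n^2/\beta\le\alpha m,\qquad K^2\le\alpha,\qquad K^{78}m\le O(\alpha^4).
\end{equation}
The first two inequalities follow from the definitions and $m\ge n$.
For the third, if $K=1$ then we use $m<n^2/\alpha\le\alpha^4$.
If $K\ge2$ then $K\le2n^{1/80}\cdot(n/m)$, and so $K^{78}m\le O(n^{158/80})\le O(\alpha^4)$.

\paragraph{Thin Pairs and Stages.}
Let
$$V_j:=\{v\in V\mid\dist_G(s_j,v)+\dist_G(v,t_j)\le k\}$$
be the set of nodes between $s_j$ and $t_j$.
As in \cite{FKN12,DK11,BBMRY13}, we call $j$ \emph{thin} if $|V_j|\le\beta$.
We measure progress on a thin pair as follows.

\begin{definition}[Stages]
For $0\le a\le b\le k$, the pair $j$ is at stage $(a,b)$ with respect to an edge set $X$ if
$$\dist_X(s_j,p^j_a)\le a\qquad\text{and}\qquad\dist_X(p^j_b,t_j)\le k-b.$$
\end{definition}

Every pair is at stage $(0,k)$, and a pair at stage $(a,a)$ is settled.
A pair can be at several stages at once, and it stays at each of them as $X$ grows.
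Let $\gamma:=1/(10k^2)$.

\begin{mdframed}[backgroundcolor=gray!10]
\begin{lemma}[Phase Lemma]\label{lem:phase}
Given $N$ thin demand pairs, an edge set $X$, and indices $a<b$, one can find in randomized polynomial time an edge set $Y$ of expected size $\Ostar(\alpha m)$ for which the following holds with high probability.
Of the pairs at stage $(a,b)$ with respect to $X$, all but at most $5\gamma N$ are settled, at stage $(a+1,b)$, or at stage $(a,b-1)$ with respect to $X\cup Y$.
\end{lemma}
\end{mdframed}

Here ``high probability'' means $1-n^{-C}$ for any desired constant $C$.

\begin{proof}[Proof of Theorem \ref{thm:pairs}, assuming Lemma \ref{lem:phase}]
Sample $\Theta((n/\beta)\log n)$ nodes, and let $X$ be the union of a shortest path in-tree and out-tree at each of them.
By \eqref{eq:params}, this uses $\Oish(\alpha m)$ edges.
With high probability the sample meets every set $V_j$ of size greater than $\beta$, so every unsettled pair is thin.

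Next we run $\lceil 2\log_2n\rceil+1$ \emph{epochs}.
An epoch takes the $N$ thin pairs that are unsettled at its start.
It applies Lemma \ref{lem:phase} to them for each $0\le a<b\le k$, in nonincreasing order of $b-a$, and adds $Y$ to $X$ after each call.
There are at most $k^2$ calls, so at most $5\gamma k^2N=N/2$ pairs are exceptions in some call.

Consider any other pair.
By downward induction on $g$, once all calls with $b-a\ge g$ have finished, this pair is settled or is at a stage with $b-a\le g-1$.
Taking $g=1$ shows that it is settled when the epoch ends.
Each epoch therefore halves the number of unsettled pairs, and with high probability none remain.

If some pair does remain, we return all of $G$; this has a negligible effect on the expected size.
There are $O(k^2\log n)$ calls in total, so the expected size is $\Ostar(\alpha m)$.
\end{proof}

\subsection{Intuition for the Proof of Lemma \ref{lem:phase}}\label{sec:intuition}

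Think of $m=n$, so that $\alpha$ is slightly below $n^{1/2}$, $\beta$ is slightly above it, and $K$ is a small power of $n$.
Suppose each demand pair has a list of $r$ nodes that contains the next node $p^j_{a+1}$ of its true walk.
Then greedy set cover advances most pairs by one stage using $\Ostar(rm)$ edges (Lemma \ref{lem:cover}).
The list $V_j$ gives ratio about $\beta$, while the trees give ratio about $n/\beta$.
Balancing these recovers the $n^{1/2}$ bound.
To beat it, we must either shorten the lists to $O(\alpha)$ or settle the demand pairs in another way.

\paragraph{Triangle Analysis.}
The trees exploit single nodes that lie between many demand pairs.
As in \cite{BS26}, we also look for \emph{pairs} of nodes that do so.
Consider the ways $(u,v)$ in which the missing middle part of a walk for $j$ could begin and end.
If there are $\beta$ well-spread choices, then connecting about $n^2/\beta$ random node pairs is likely to settle $j$.

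Otherwise, after a few nodes are set aside, each end $v$ is compatible with at most $K$ starts $u$.
Now fix one candidate walk as a base path.
Any candidate walk that runs into it can follow it to its end $v$, so only $K$ starts can lead into it.
This makes the candidate walks rigid: knowing one edge of a walk leaves only $\Ostar(K^{O(1)})$ choices for the later edges.

\paragraph{Propagation.}
In the rigid case, we guess one edge of $H^*$.
Many true walks use it, and rigidity gives short lists for their other edges.
Those edges lie on further true walks, so we can repeat.
Each step multiplies the ratio of candidates to true edges by $\Ostar(K^7)$.
Since $H^*$ has only $m$ edges, one of the first four steps enlarges the set of true edges by a factor of at most $m^{1/4}$.
At that step the candidates serve many demand pairs per edge.
Guessing part of the optimum and following neighborhoods is a technique from algorithms for Label Cover and Densest $k$-Subgraph \cite{CHK11,BCCFV10}, which was applied to low-degree $2$-spanners in \cite{CDK12}.

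\paragraph{Attaching the Ends.}
Propagation finds middle parts, but we must still buy the two edges that attach a middle part to $X$.
We can afford a random $1/K$ fraction of the attaching edges.
We therefore try to collect $K^2$ middle parts with distinct ends for each demand pair.
If we succeed, one of them is likely to be attached on both sides.
If we fail, then one of the true ends is usually among the few ends collected, which gives a short list.

\subsection{Main Algorithm}\label{sec:alg}

Fix the input to Lemma \ref{lem:phase}, and let $\delta:=\gamma N/m$.

The case $b=a+1$ is simple.
While some edge would settle at least $\delta$ more demand pairs, add it to $Y$.
This adds at most $m/\gamma$ edges.
Afterwards, each unsettled pair at stage $(a,b)$ would be settled by its edge $(p^j_a,p^j_b)\in H^*$, so there are fewer than $\delta m=\gamma N$ such pairs.

From now on assume $b\ge a+2$, and write
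$$\ell:=b-a-2,\qquad u_j:=p^j_{a+1},\qquad v_j:=p^j_{b-1}.$$
An edge $(x,u)$ \emph{opens $u$ on the left for $j$} if $\dist_X(s_j,x)\le a$.
An edge $(v,y)$ \emph{opens $v$ on the right for $j$} if $\dist_X(y,t_j)\le k-b$.
A pair at stage $(a,b)$ advances as required if $Y$ opens $u_j$ on the left or $v_j$ on the right.
Also, by adding up lengths,
\begin{equation}\label{eq:settle}
\text{$j$ is settled if $Y$ opens some $u$ on the left and $v$ on the right, and }\dist_Y(u,v)\le\ell.
\end{equation}

\begin{lemma}[Covering Lists]\label{lem:cover}
Given node sets $U_j$ of size at most $r$, one can find in polynomial time a set of at most $rm/\gamma$ edges that opens $u_j$ on the left for all but at most $\gamma N$ of the pairs that are at stage $(a,b)$ and have $u_j\in U_j$.
The same holds for $v_j$ on the right.
\end{lemma}
\begin{proof}
While some edge opens a previously unopened node of $U_j$ for at least $\delta$ pairs $j$, select it.
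The lists have at most $rN$ entries in total, so we select at most $rN/\delta=rm/\gamma$ edges.
Charge each exceptional pair to its edge $(p^j_a,u_j)\in H^*$, which opens $u_j$.
By the halting condition, each of the $m$ edges of $H^*$ is charged fewer than $\delta$ times.
The right side is symmetric.
\end{proof}

The algorithm uses two more subroutines, which are specified by the lemmas that follow it.

\begin{mdframed}[backgroundcolor=blue!10]
\textbf{Algorithm $\textsc{Phase}(X,a,b)$.} Initially $Y\gets\emptyset$.
\begin{enumerate}
\item \emph{Reserve edges.}
Apply Lemma \ref{lem:cover} on each side with $U_j=V_j$, obtaining edge sets $F_L,F_R$ of size at most $\beta m/\gamma$.
Do not add them to $Y$.
Let $A_j\subseteq V_j$ be the nodes that $F_L$ opens on the left for $j$, and $B_j\subseteq V_j$ the nodes that $F_R$ opens on the right.

\item \emph{Build pair graphs.}
Let $\Gamma_j$ be the bipartite graph on disjoint copies of $A_j$ and $B_j$ consisting of the pairs $(u,v)$ with $\dist_G(u,v)\le\ell$.
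Let $M_j\subseteq\Gamma_j$ be an inclusion-maximal subgraph of maximum degree at most $K$.
Call $j$ \emph{rich} if $M_j$ has at least $\beta$ pairs, and \emph{poor} otherwise.

\item \emph{Connect random pairs.}
Repeat $\Theta(\log n)$ times.
Choose independent sets $S_L,S_R\subseteq V$, each containing every node independently with probability $q:=\beta^{-1/2}$.
Add to $Y$ the edges of $F_L$ with head in $S_L$, the edges of $F_R$ with tail in $S_R$, and a shortest path for each pair in $S_L\times S_R$ at distance at most $\ell$.

\item \emph{Mark heavy nodes.}
For each poor $j$, mark the heavy nodes of $\Gamma_j$ using Lemma \ref{lem:rigid}.

\item \emph{Collect middle parts.}
Compute $Z$ and the matchings $T_j$ using Lemma \ref{lem:match}.
Add $Z$ to $Y$.

\item \emph{Attach middle parts.}
Repeat $\Theta(\log n)$ times.
Add each edge of $F_L$ to $Y$ with probability $1/K$, and then do the same for $F_R$, with all choices independent.

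\item \emph{Advance.}
Apply Lemma \ref{lem:cover} on each side and add the output to $Y$.
For poor $j$, the list $U_j$ holds the nodes on that side of $\Gamma_j$ that are heavy or matched in $T_j$.
For rich $j$, it is empty.
\end{enumerate}
\end{mdframed}

A pair of $\Gamma_j$ is \emph{light} if neither of its ends is marked heavy.
A \emph{light walk} for $j$ is a walk in $G$ with exactly $\ell$ edges whose first and last nodes form a light pair.
Let $Q_j$ be the set of ordered pairs of edges $(e,f)$, possibly with $e=f$, that lie on a common light walk for $j$.
This set can be computed by reachability queries in the graph with $\ell+1$ layers, each a copy of $V$.

\begin{mdframed}[backgroundcolor=gray!10]
\begin{lemma}[Rigidity]\label{lem:rigid}
For each poor $j$, one can mark in polynomial time at most $2\alpha$ nodes on each side of $\Gamma_j$ as heavy, so that $|Q_j|\le\Lambda\alpha$, where $\Lambda:=2k^4K^7$.
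\end{lemma}
\end{mdframed}

Given a matching $T_j\subseteq\Gamma_j$, we say that a poor demand pair $j$ is \emph{waiting} if $|T_j|<K^2$ and $(u_j,v_j)$ is a light pair of $\Gamma_j$ with both ends unmatched.

\begin{mdframed}[backgroundcolor=gray!10]
\begin{lemma}[Collecting Middle Parts]\label{lem:match}
In polynomial time, one can find an edge set $Z$ of size $\Ostar(\alpha m)$ and, for each poor $j$, a matching $T_j\subseteq\Gamma_j$ with $|T_j|\le K^2$, such that:
\begin{enumerate}
\item every $(u,v)\in T_j$ has $\dist_Z(u,v)\le\ell$, and
\item fewer than $\gamma N$ demand pairs are waiting.
\end{enumerate}
\end{lemma}
\end{mdframed}

\subsection{Bounding Size and Progress}

\begin{lemma}\label{lem:sample}
With high probability, $X\cup Y$ settles every rich pair, and every poor pair $j$ with $|T_j|=K^2$.
\end{lemma}
\begin{proof}
It suffices to show that one repetition of Step 3 or Step 6 settles the pair with constant probability.

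Suppose $j$ is rich.
Fix exactly $\beta$ pairs of $M_j$, and let $\xi$ count those that lie in $S_L\times S_R$.
Then $\mathbb{E}[\xi]=\beta q^2=1$.
Each pair of $M_j$ shares an end with at most $2K$ others, so
$$\mathbb{E}[\xi^2]\le\beta q^2+2K\beta q^3+\beta^2q^4\le4,$$
where we used $Kq=(K/\alpha)^{1/2}\le1$.
Hence $\Pr[\xi>0]\ge\mathbb{E}[\xi]^2/\mathbb{E}[\xi^2]\ge1/4$.
If a pair $(u,v)$ is counted by $\xi$, then Step 3 opens both ends and connects them.
So $j$ is settled by \eqref{eq:settle}.

Now suppose $|T_j|=K^2$.
For each $(u,v)\in T_j$, fix an edge of $F_L$ that opens $u$ and an edge of $F_R$ that opens $v$.
Since $T_j$ is a matching, the edges fixed on each side are distinct.
Step 6 therefore picks both edges of some pair with probability $1-(1-K^{-2})^{K^2}\ge1/2$.
That pair is connected in $Z$, so \eqref{eq:settle} applies again.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:phase}, assuming Lemmas \ref{lem:rigid} and \ref{lem:match}]
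By \eqref{eq:params}, the expected size of $Y$ is at most
$$\underbrace{\Oish\left(\frac{q\beta m}{\gamma}+\frac{kn^2}{\beta}\right)}_{\text{Step 3}}
+\underbrace{\Ostar(\alpha m)}_{\text{Step 5}}
+\underbrace{\Oish\left(\frac{\beta m}{\gamma K}\right)}_{\text{Step 6}}
+\underbrace{\frac{2(2\alpha+K^2)m}{\gamma}}_{\text{Step 7}}
\le\Ostar(\alpha m).$$

Assume the event of Lemma \ref{lem:sample}.
Set aside the waiting pairs and the exceptions from the four calls to Lemma \ref{lem:cover}.
These number at most $5\gamma N$.
Let $j$ be any other pair that is at stage $(a,b)$ with respect to $X$, and suppose that $X\cup Y$ does not settle it.
Then $j$ is poor and $|T_j|<K^2$.

Step 1 gives $u_j\in A_j$ and $v_j\in B_j$, and the true walk shows that $(u_j,v_j)\in\Gamma_j$.
Since $j$ is not waiting, one of these two ends is heavy or matched.
Step 7 opens that end, so $j$ reaches stage $(a+1,b)$ or $(a,b-1)$.
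\end{proof}

\subsection{Proof of Lemma \ref{lem:rigid} and Triangle Analysis}

Fix a poor demand pair $j$.
Call a node of $\Gamma_j$ \emph{saturated} if it has degree $K$ in $M_j$.
Each side has fewer than $\beta/K=\alpha$ saturated nodes.
By maximality, every pair of $\Gamma_j$ with two unsaturated ends belongs to $M_j$.

A \emph{strand} is a walk $(w_0,\dots,w_\ell)$ in $G$ from an unsaturated node of $A_j$ to an unsaturated node of $B_j$.
Its \emph{states} are the pairs $(w_i,i)$.
Every strand extends to an $s_j\leadsto t_j$ walk with at most $k$ edges, so its nodes lie in $V_j$.
Thus at most $k\beta$ states occur on strands.
If two strands share a state, then following the first up to that state and the second after it gives another strand.
We call this operation \emph{splicing}.

For unsaturated $u\in A_j$, let $R(u)$ be the set of states on strands that start at $u$.

\begin{lemma}[Base Path]\label{lem:base}
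Each state belongs to $R(u)$ for at most $K$ nodes $u$.
\end{lemma}
\begin{proof}
Fix a strand through the state as a base path, and let $v$ be its last node.
If the state belongs to $R(u)$, then we can splice a strand from $u$ onto the base path to get a strand from $u$ to $v$.
So $(u,v)\in\Gamma_j$.
Both ends are unsaturated, so $(u,v)\in M_j$.
The lemma follows because $v$ has degree at most $K$ in $M_j$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:rigid}]
Lemma \ref{lem:base} gives
$$\sum_u|R(u)|\le k\beta K=\alpha\cdot kK^2.$$
Hence at most $\alpha$ nodes $u$ have $|R(u)|>kK^2$.
Mark these nodes and all saturated nodes as heavy.
Every light walk is then a strand.

Up to order, a pair in $Q_j$ is described by the four states at the ends of its two edges on some light walk.
There are at most $k\beta$ choices for the earliest of these states, which we call $\sigma$.
For each $\sigma$, fix one light walk through it, and let $u$ be the start of that walk.
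By splicing, on \emph{every} light walk through $\sigma$, all states from $\sigma$ onwards belong to $R(u)$.
Since $u$ is not heavy, each of the other three states has at most $kK^2$ choices.
Therefore
\[|Q_j|\le2\cdot k\beta\cdot(kK^2)^3=2k^4K^7\alpha.\qedhere\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:match} and the $\val$ Function}

\begin{definition}[$\val$ function]
For edges $e,f$ of $G$, let
$$\val(e,f):=\left|\{\text{poor } j\mid(e,f)\in Q_j\}\right|.$$
An edge $e$ is \emph{popular} if $\sum_f\val(e,f)>\Lambda N/m$.
\end{definition}

By Lemma \ref{lem:rigid}, all values together sum to at most $\Lambda\alpha N$.
So the set $E_{\mathrm{pop}}$ of popular edges has size at most $\alpha m$.

Let $\lambda:=\lfloor\log_2N\rfloor+1$.
For each unpopular edge $e_0$ and each choice of thresholds $\theta_0,\dots,\theta_3\in\{1,2,4,\dots,2^{\lambda-1}\}$, define
\begin{equation}\label{eq:grow}
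Z_0:=\{e_0\},\qquad Z_{r+1}:=\Big\{\text{unpopular } f\ \Big|\ \sum_{e\in Z_r}\val(e,f)\ge\theta_r\Big\}.
\end{equation}
The \emph{candidate sets} are the empty set and all sets $Z_1,\dots,Z_4$ obtained in this way.
There are polynomially many.

Given the current matchings, a candidate set $Z'$ \emph{serves} a poor demand pair $j$ if $|T_j|<K^2$ and some light pair $(u,v)\in\Gamma_j$ with both ends unmatched has $\dist_{Z'\cup E_{\mathrm{pop}}}(u,v)\le\ell$.
Set
$$\Delta:=\frac{2k\lambda\Lambda}{\gamma}=\Ostar(K^7),\qquad\rho:=\frac{k\lambda}{\delta}\cdot\left(\Delta^{10}m\right)^{1/4}.$$
A candidate set is \emph{efficient} if it serves at least one demand pair and has at most $\rho$ edges per demand pair served.

\begin{mdframed}[backgroundcolor=gray!10]
\begin{lemma}[Propagation]\label{lem:prop}
For any matchings $\{T_j\}$ under which at least $\gamma N$ demand pairs are waiting, some candidate set is efficient.
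\end{lemma}
\end{mdframed}

\begin{proof}[Proof of Lemma \ref{lem:match}, assuming Lemma \ref{lem:prop}]
Start with $Z=E_{\mathrm{pop}}$ and empty matchings.
While there is an efficient candidate set, add it to $Z$, and for each demand pair $j$ that it serves, add one witnessing pair $(u,v)$ to $T_j$.
Efficiency can be tested in polynomial time without knowing the true walks.
The first property of the lemma holds by construction, and the second holds at termination by Lemma \ref{lem:prop}.

The matchings receive at most $K^2N$ pairs in total.
This bounds the number of iterations.
Together with \eqref{eq:params}, it also gives
\[|Z|\le\alpha m+\rho K^2N\le\alpha m+\Ostar\left(m\cdot(K^{78}m)^{1/4}\right)\le\Ostar(\alpha m).\qedhere\]
\end{proof}

\subsection{Proof of Lemma \ref{lem:prop}}

For each waiting pair $j$, the part of its true walk from $u_j$ to $v_j$ is a light walk.
Let $E_j\subseteq H^*$ be the set of unpopular edges on that part.
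Then $|E_j|\le k$ and $E_j\times E_j\subseteq Q_j$, and every candidate set containing $E_j$ serves $j$.
If some $E_j$ is empty, then the empty set is efficient.
So assume that none is empty.

While some edge lies in at least one but fewer than $\delta$ of the remaining sets $E_j$, discard those demand pairs.
This happens at most $m$ times, so fewer than $\delta m=\gamma N$ pairs are discarded.
A nonempty set $W$ of waiting pairs remains.
Every edge of $C:=\bigcup_{j\in W}E_j$ lies in $E_j$ for at least $\delta$ pairs $j\in W$.

\begin{lemma}[One Step]\label{lem:step}
Let $Z_r$ be a set of unpopular edges, and let $C_r\subseteq Z_r\cap C$ be nonempty.
There is a threshold $\theta_r$ for which the set $Z_{r+1}$ in \eqref{eq:grow} serves at least $\delta|C_r|/(k\lambda)$ demand pairs and contains a nonempty set $C_{r+1}\subseteq C$ with
$$\frac{|Z_{r+1}|}{|C_{r+1}|}\le\Delta\cdot\frac{|Z_r|}{|C_r|}.$$
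\end{lemma}
\begin{proof}
Let $D:=\{j\in W\mid E_j\cap C_r\ne\emptyset\}$.
Double counting gives $|D|\ge\delta|C_r|/k$.
For $f\in C$, let $\load(f)$ be the number of pairs $j\in D$ with $f\in E_j$.
Each such $j$ has $(e,f)\in Q_j$ for some $e\in C_r$, so
$$\load(f)\le\sum_{e\in Z_r}\val(e,f).$$

For each $j\in D$, the minimum load over $E_j$ lies between $1$ and $N$.
Hence there is a threshold $\theta_r$, and a set $D'\subseteq D$ of size at least $|D|/\lambda$, such that this minimum lies in $[\theta_r,2\theta_r)$ for every $j\in D'$.
Every $j\in D'$ has $E_j\subseteq Z_{r+1}$, and so is served.

Let $C_{r+1}\subseteq Z_{r+1}$ be the set of edges of $C$ with load in $[\theta_r,2\theta_r)$.
Each $j\in D'$ has one of these edges in $E_j$, so
$$|C_{r+1}|\ge\frac{|D'|}{2\theta_r}\ge\frac{\gamma N\,|C_r|}{2k\lambda m\theta_r}.$$
On the other hand, the edges of $Z_r$ are unpopular, so
$$|Z_{r+1}|\le\frac{1}{\theta_r}\sum_{e\in Z_r}\sum_f\val(e,f)\le\frac{\Lambda N\,|Z_r|}{m\theta_r}.$$
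Dividing the second bound by the first proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:prop}]
Choose any $e_0\in C$, let $C_0=Z_0=\{e_0\}$, and apply Lemma \ref{lem:step} four times.
This gives candidate sets $Z_1,\dots,Z_4$ with $|Z_r|\le\Delta^r|C_r|$.
Let $N_r\ge1$ be the number of demand pairs served by $Z_r$.
Then
$$\prod_{r=1}^4\frac{|Z_r|}{N_r}
\le\prod_{r=1}^4\frac{k\lambda}{\delta}\cdot\Delta^r\cdot\frac{|C_r|}{|C_{r-1}|}
=\left(\frac{k\lambda}{\delta}\right)^4\Delta^{10}\,|C_4|
\le\rho^4,$$
since $C_4\subseteq H^*$.
So one of these four sets is efficient.
\end{proof}

This completes the proofs of Theorems \ref{thm:main} and \ref{thm:pairs}.

\section{Steiner Forests and Distance Preservers}\label{sec:dsf}

We now prove Theorem \ref{thm:dsf}.
As in \cite{FKN12,BBMRY13,CDKL20}, we round a flow LP and then connect terminals to random hubs.
The new step is to measure the cost of reaching a hub \emph{after} the rounding.
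We show that if this cost is about $h$ for a demand pair, then that pair has about $h\sqrt n$ usable hubs.
The two factors of $h$ then cancel.

\paragraph{The Construction.}
For Steiner forest, call every walk \emph{admissible}.
For distance preservers, call only shortest paths admissible.
We may assume that each demand pair $(s,t)$ has $s\ne t$.
Let $G_{s,t}$ be the union of its admissible $s\leadsto t$ walks.
Solve the LP that minimizes $\sum_ex_e$ over capacities $x\ge0$ supporting a unit $s\leadsto t$ flow in $G_{s,t}$, separately for each demand pair.
Its value is at most the optimum, which we again denote by $\opt$.

\begin{enumerate}
\item Put each edge $e$ in $X$ independently with probability $\min\{1,\sqrt n\,x_e\}$.
Let $d(u,v)$ be the minimum number of edges outside $X$ on an admissible $u\leadsto v$ walk.

\item For each power of two $h\le n$, sample each node as a hub with probability $\min\{1,c\log^3n/(h\sqrt n)\}$, where $c$ is a large constant.
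For each source $s$ and hub $v$ with $d(s,v)<2h$, add a walk attaining $d(s,v)$.
Do the same for each hub $v$ and sink $t$ with $d(v,t)<2h$.
\end{enumerate}

The output is $X$ together with these walks.
If it is infeasible, we return all of $G$ instead.

\paragraph{Correctness.}
For a demand pair $(s,t)$, a nonempty set $U\subseteq V$, and a labeling $\phi:U\to\{0,\dots,n\}$, call an edge $(u,v)$ of $G_{s,t}$ \emph{rising} if $u,v\in U$ and $\phi(u)<\phi(v)$.
The next lemma extends the union bound of \cite{BBMRY13} from one cut to a sequence of level cuts.

\begin{lemma}\label{lem:rising}
With probability $1-O(n^{-4})$, the following holds for all $(s,t),U,\phi$.
If no rising edge is in $X$, then the rising edges have total capacity at most $9|U|\ln n/\sqrt n$.
\end{lemma}
\begin{proof}
There are at most $n^2\cdot n^{3r}$ choices with $|U|=r$.
An edge set of capacity greater than $9r\ln n/\sqrt n$ avoids $X$ with probability at most $n^{-9r}$.
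The lemma follows by summing over $r\ge1$.
\end{proof}

Assume this event, and let $(s,t)$ be a demand pair with $d(s,t)\ge1$.
Decompose its unit flow into paths.
Define the \emph{height} of a path to be the largest value of $d(s,v)$ or $d(v,t)$ over its nodes $v$.
Heights lie between $1$ and $n$.
So for some power of two $h$, the paths with height in $[h,2h)$ carry $\Omega(1/\log n)$ flow.
Let $U$ be the set of nodes on these paths.
Every $v\in U$ has $d(s,v)<2h$ and $d(v,t)<2h$.

Suppose that at least half of this flow is on paths containing a node $v$ with $d(s,v)\ge h$.
Take $\phi(v):=d(s,v)$.
Along an edge of $G_{s,t}$ this label increases by at most one, and it does not increase if the edge is in $X$.
So no rising edge is in $X$, and each of these paths has at least $h$ rising edges.
The rising edges therefore have total capacity $\Omega(h/\log n)$.
In the remaining case, at least half of the flow is on paths containing a node with $d(v,t)\ge h$, and the same argument applies to $\phi(v):=n-d(v,t)$.

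In both cases, Lemma \ref{lem:rising} gives $|U|\ge\Omega(h\sqrt n/\log^2n)$.
With high probability, some $v\in U$ is sampled as a hub at scale $h$.
The two walks added for $v$ join to form an admissible $s\leadsto t$ walk.
Thus we fall back on all of $G$ with probability only $O(n^{-4})$.

\paragraph{Bound on Size.}
The first step adds at most $\sqrt n\cdot\opt$ edges in expectation.
Every source has an outgoing edge in the optimum, and every sink has an incoming edge, so there are at most $2\opt$ sources and sinks.
At each of the $O(\log n)$ scales, the expected number of new edges is therefore at most
$$\underbrace{2\opt}_{\text{terminals}}\cdot\underbrace{\frac{c\sqrt n\log^3n}{h}}_{\text{hubs}}\cdot\underbrace{2h}_{\text{new edges per walk}}=O\left(\sqrt n\log^3n\right)\cdot\opt.$$
This proves Theorem \ref{thm:dsf}. \qed

\end{document}
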